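\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lem}[teo]{Lemma}
\newtheorem{coro}[teo]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[teo]{Remark}
\newcommand\A{{\cal A}}
\newcommand\M{{\cal M}}
\newcommand\N{{\cal N}}
\newcommand\h{{\cal H}}
\newcommand\oo{{\cal O}}
\newcommand\E{{\mathbb E}\,}
\newcommand\re{{\rm Re}\,}
\newcommand\tn[1]{|\!|\!|#1|\!|\!|}

\begin{document}

\title{Minimal liftings and strong amenability of nuclear $C^*$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent Let $\A$ be a unital $C^*$-algebra. It is called strongly amenable if it has an approximate diagonal formed by convex combinations of the tensors $u\otimes u^*$, with $u$ unitary. We prove that this happens if and only if $\A$ is nuclear and each nonzero quotient of $\A$ has a tracial state. This identifies the class introduced by Johnson in 1972, and proves the conjecture that strong and symmetric amenability coincide for $C^*$-algebras. Moreover, the unitaries can be chosen of the form
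$$
u=e^z,\qquad z^*=-z,\quad \|z\|\le \pi/2,
$$
and the radius $\pi/2$ is optimal whenever $\A$ is infinite dimensional. They are obtained by exponentiating minimal liftings of random directions in the unitary orbit of a vector. The same construction determines all the $C^*$-algebras whose unitary group is skew-amenable in the weak topology.
\end{abstract}

\section{Introduction}

Let $\A$ be a unital $C^*$-algebra, not necessarily separable. We write $U(\A)$ for its unitary group and $\A_{ah}$ for its skew-hermitian part. The projective tensor product $\A\hat\otimes\A$ is a bimodule with the operations $a\cdot(b\otimes c)\cdot d=ab\otimes cd$. An {\it approximate diagonal} is a bounded net $\Delta_\lambda\in\A\hat\otimes\A$ whose image under the multiplication map tends to $1$, and such that
$$
\|a\cdot\Delta_\lambda-\Delta_\lambda\cdot a\|\to 0\quad\hbox{ for all } a\in\A.
$$
By the theorems of Connes \cite{connes2} and Haagerup \cite{haagerup1}, such a net exists exactly when $\A$ is nuclear. Johnson \cite{johnson1,johnson2} introduced two finer properties, which we formulate as in \cite{ozawa1}. The algebra is {\it symmetrically amenable} if the $\Delta_\lambda$ can be chosen invariant under the flip $b\otimes c\mapsto c\otimes b$. It is {\it strongly amenable} if they can be chosen in
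$$
{\rm conv}\{u\otimes u^*: u\in U(\A)\}.
$$

Nuclearity does not suffice for either property, because both force $\A$ to have the {\it QTS property}: every nonzero quotient of $\A$ has a tracial state. Thus the Cuntz algebras are not strongly amenable \cite{rosenberg}. Ozawa \cite{ozawa1} proved that $\A$ is symmetrically amenable if and only if it is nuclear and has the QTS property. The problem we study is whether these algebras are strongly amenable. It is recorded as a long-standing conjecture by Alekseev, Schmidt and Thom \cite{ast}, who refer to Bunce \cite{bunce}.

One step of our proof is related to the geometry of homogeneous spaces of unitary groups. Andruchow, Larotonda and Recht \cite{alr}, following \cite{dmr}, treat a problem on an orbit by moving it to the group: a tangent vector at a point $x$ is replaced by a skew-hermitian lifting $z$ of least norm, and the curve $e^{tz}\cdot x$ is then a minimal geodesic. We use exponentials of this kind for the orbit of a vector $\xi$ in a representation of $\A^{**}$. The difficulty of the problem lies in the properly infinite summand of $\A^{**}$, where the known averaging procedures yield isometries instead of unitaries. It is overcome by two facts:
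\begin{enumerate}
\item If $y^*y\xi$ is close to $\xi$ and $y^*\xi$ is close to $0$, then the direction $y\xi$ has an explicit approximate minimal lifting $\zeta$. The unitary $u=e^{\frac\pi2\zeta}$ satisfies $u\xi\approx y\xi$ and $u^*\xi\approx -y\xi$, so that the single element $y$ controls both $u$ and $u^*$.
\item The traces on the quotients of $\A$ provide Gaussian random elements $y$ of this kind whose distribution is almost invariant under left multiplication by given unitaries of $\A$.
\end{enumerate}
From them we derive our main results:
\begin{enumerate}
\item $\A$ is strongly amenable if and only if it is nuclear and has the QTS property. In that case there is an approximate diagonal in
$$
{\rm conv}\{e^z\otimes e^{-z}: z\in\A_{ah},\ \|z\|\le\pi/2\},
$$
and no smaller radius will do if $\dim\A=\infty$ (Theorem \ref{main} and Proposition \ref{radius}).
\item The group $U(\A)$, with the weak topology, is skew-amenable in the sense of Pestov \cite{pestov} if and only if $\A$ has the QTS property and every tracial state of $\A$ generates an injective von Neumann algebra (Theorem \ref{skew}).
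\end{enumerate}
For example, every simple, unital, stably finite nuclear $C^*$-algebra is strongly amenable. No hypothesis on comparison, on the set of traces or on $K$-theory is needed.

Strong amenability was known for type I algebras and for the algebras of amenable discrete groups \cite{johnson1}, and it is preserved by crossed products by such groups \cite{rosenberg}. It was proved in \cite{ast} for inductive limits of one-dimensional noncommutative CW-complexes, which include the stably finite classifiable algebras with torsion-free $K_0$. Conjecture 1.1 of \cite{ast} asserts that nuclearity with QTS is equivalent to each of the following: symmetric amenability, strong amenability, amenability of $U(\A)$ in norm, and skew-amenability of $U(\A)$ in the weak topology. Ozawa \cite{ozawa2} confirmed part of it under restrictions on the traces. In particular he obtained our second result for simple monotracial algebras, and so showed that skew-amenability does not imply nuclearity. The norm topology is not considered here.

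Several other ideas are borrowed. The passage to $\A^{**}$ through the noncommutative Grothendieck inequality, and the use of isometries in the properly infinite case, are due to Haagerup \cite{haagerup1}. Finite families which are almost invariant up to a scalar unitary matrix appear in \cite{kos}, and Ozawa \cite{ozawa2} uses them to average over isometries; our Proposition \ref{columns} is close to the results of \cite{ozawa1,ozawa2}. Rotations with a codiagonal exponent go back to Davis \cite{davis}. From \cite{alr} we take the exponential form of the lifting only, since we need an approximate version of it, which we prove directly.

The paper is arranged as follows. Section 2 fixes the notation and deals with the finite summand of $\A^{**}$. Section 3 contains the lifting, and Section 4 constructs the random elements to be lifted. Strong amenability is characterized in Section 5, and skew-amenability in Section 6. In Section 7 we ask when the unitaries can be replaced by symmetries, and answer this for algebras of real rank zero.

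\section{Seminorms and the finite summand}

If $\varphi$ is a positive functional on a $C^*$-algebra, put
$$
\|a\|_\varphi=\varphi(a^*a)^{1/2},\qquad \|a\|_\varphi^\sharp=\left(\|a\|_\varphi^2+\|a^*\|_\varphi^2\right)^{1/2}.
$$
Then $\|ab\|_\varphi\le\|a\|\,\|b\|_\varphi$. If $g$ is unitary and $\varphi_g=\varphi(g\cdot g^*)$, then $\|ga\|_\varphi=\|a\|_\varphi$ and $\|ag^*\|_\varphi=\|a\|_{\varphi_g}$. We write $|a|^2=a^*a$. A {\it symmetry} is a hermitian unitary.

We decompose
$$
\M=\A^{**}=\M_1\oplus\M_2,
$$
with $\M_1$ finite and $\M_2$ properly infinite (or zero), and call $p_1,p_2$ the units of the summands. States of $\A$ are identified with normal states of $\M$. The seminorms $\|\ \|^\sharp_\varphi$ define the strong$^*$ topology of $\M$. We say that $\A$ satisfies (H) if $\pi_\tau(\A)''$ is injective for every tracial state $\tau$, where $\pi_\tau$ is the GNS representation. Since $\M_1$ is a direct product of algebras of this form, (H) means that $\M_1$ is injective.

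\begin{rem}\label{known}
The following results will be used.
\begin{enumerate}
\item If $\A$ is nuclear, then $\M$ is injective \cite{choieffros}. In particular (H) holds.
\item Injective von Neumann algebras are approximately finite dimensional \cite{connes1,elliott}. Thus, given finitely many unitaries $g$ in such an algebra, a normal positive functional $\varphi$ and $\varepsilon>0$, there are a finite dimensional unital $*$-subalgebra $\N$ and unitaries $g'\in\N$ with $\|g-g'\|_\varphi^\sharp<\varepsilon$.
\item If $V$ is a bounded bilinear form on $\A\times\A$, there are states $\varphi_1,\dots,\varphi_4$ such that
$$
|V(a,b)|\le\|V\|\left(\varphi_1(a^*a)+\varphi_2(aa^*)\right)^{1/2}\left(\varphi_3(b^*b)+\varphi_4(bb^*)\right)^{1/2}
$$
(the Grothendieck inequality \cite{haagerup2}). Therefore, after multiplication by a common positive constant, any finite set of such forms satisfies
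\begin{equation}\label{groth}
|V(a,b)|\le\|a\|_\varphi^\sharp\,\|b\|_\varphi^\sharp
\end{equation}
for a single state $\varphi$. These forms extend by continuity to $\M\times\M$, and (\ref{groth}) still holds there.
\item By Kaplansky's density theorem, each $z\in\M_{ah}$ is the strong$^*$ limit of a net $z_\lambda\in\A_{ah}$ with $\|z_\lambda\|\le\|z\|$. Then $e^{z_\lambda}\to e^z$ in the same topology. In particular $U(\A)$ is strong$^*$ dense in $U(\M)$.
\end{enumerate}
\end{rem}

Our random elements of $\M$ are norm continuous functions, of at most polynomial growth, of finitely many Gaussian scalars and random unitary matrices. Their expectations, denoted by $\mathbb E$, are Bochner integrals.

\begin{lem}\label{matrices}
Let $\N$ be a finite dimensional $C^*$-algebra, and let $h$ be a Haar distributed element of $U(\N)$.
\begin{enumerate}
\item There is a finite family $(x_j)$ in $\N$ with $\sum x_j^*x_j=\sum x_jx_j^*=1$, such that for each $g\in U(\N)$ one has $gx_j=\sum_l\sigma_{jl}x_l$ for some scalar unitary matrix $\sigma$.
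\item There is a random symmetry $s\in\N$, with the same distribution as $-s$, such that $\E(s\otimes s)=\E(h\otimes h^*)$.
\end{enumerate}
\end{lem}
\begin{proof}
In each simple summand $M_d(\mathbb C)$ of $\N$ take the elements $d^{-1/2}e_{ab}$, where $e_{ab}$ are the matrix units. Together they form a family as in the first assertion, because $ge_{ab}=\sum_c g_{ca}e_{cb}$. By Schur's orthogonality relations, $\E(h\otimes h^*)=\sum x_j\otimes x_j^*$.

We choose the components of $s$ in the simple summands independently. They will have mean zero, so it suffices to treat $\N=M_d(\mathbb C)$. Take the distribution of $s$ invariant under unitary conjugation and change of sign, with $\E(Tr\,s)^2=1$. To achieve this, let $Tr\,s=\pm1$ if $d$ is odd. If $d$ is even, let $Tr\,s=\pm2$ with total probability $1/4$, and $Tr\,s=0$ otherwise. The case $d=1$ is clear, so let $d\ge2$. The tensor $\E(s\otimes s)$ commutes with $g\otimes g$ for all unitaries $g$, hence
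$$
\E(s\otimes s)=\alpha\,1\otimes1+\beta\sum_{a,b}e_{ab}\otimes e_{ba}.
$$
The multiplication map gives $\alpha+d\beta=1$, and $Tr\otimes Tr$ gives $d^2\alpha+d\beta=1$. Thus $\alpha=0$ and $\beta=1/d$, as required.
\end{proof}

In the finite summand, an approximation of $g$ survives right multiplication by arbitrary unitaries. This fails in $\M_2$.

\begin{lem}\label{finite}
Assume (H). Let $F\subset U(\A)$ be finite, $\varphi$ a state and $\varepsilon>0$. There are a finite dimensional unital $*$-subalgebra $\N_1\subset\M_1$ and, for each $g\in F$, a unitary $g_1\in\N_1$, such that
$$
\|(g-g_1)h\|_\varphi^\sharp<\varepsilon\quad\hbox{ for all }h\in U(\M_1).
$$
\end{lem}
\begin{proof}
Let $\tau$ be the composition of the center-valued trace of $\M_1$ with $\varphi$. Its support $q$ is central, and $\varphi(p_1-q)=\tau(p_1-q)=0$. On bounded subsets of $\M_1q$, the norm $\|\ \|_\tau$ induces the strong$^*$ topology. Hence there is $\delta>0$ such that $\|a\|_\varphi^\sharp<\varepsilon$ for all $a\in\M_1$ with $\|a\|\le2$ and $\|a\|_\tau<\delta$. By Remark \ref{known}.2 we can choose $\N_1$ and $g_1$ with $\|gp_1-g_1\|_\tau<\delta$. Since $\tau$ is a trace, $\|(g-g_1)h\|_\tau<\delta$ as well.
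\end{proof}

\section{Minimal liftings in the orbit of a vector}

Let ${\cal B}$ be a unital $C^*$-algebra acting on a Hilbert space, and let $\oo=U({\cal B})\xi$ be the orbit of a unit vector. As in \cite{alr,dmr}, a vector $X\in{\cal B}_{ah}\xi$ tangent to $\oo$ at $\xi$ is measured by the quotient norm
$$
\|X\|_\xi=\inf\{\|z\|: z\in{\cal B}_{ah},\ z\xi=X\}\ge\|X\|,
$$
and an element $z$ which attains the infimum is a {\it minimal lifting} of $X$. We shall give a formula for a minimal lifting of $X=y\xi$ when $y^*y\xi=\xi$ and $y^*\xi=0$. It is essential for us that the formula does not involve $\xi$, and that it tolerates errors in these two equations. For $y\in{\cal B}$ and a positive functional $\varphi$, the error is measured by
$$
\eta_\varphi(y)=\|1-y^*y\|_\varphi+\|y^*\|_\varphi.
$$

Let $\chi:[0,\infty)\to[0,1]$ be the continuous function equal to $(2t-1)_+$ for $t\le1$ and to $t^{-1/2}$ for $t\ge1$. Define
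$$
w=y\,\chi(y^*y)\,(1-2yy^*)_+,\qquad \zeta(y)=w-w^*,\qquad R(y)=e^{\frac\pi2\zeta(y)}.
$$
The maps $\zeta:{\cal B}\to{\cal B}_{ah}$ and $R:{\cal B}\to U({\cal B})$ are norm continuous.

\begin{teo}\label{lift}
Let $y\in{\cal B}$, $\zeta=\zeta(y)$ and $u=R(y)$. Then $\|\zeta\|\le1$. For every positive functional $\varphi$, writing $\eta=\eta_\varphi(y)$, we have
\begin{enumerate}
\item $\|\zeta-y\|_\varphi\le3\eta$ and $\|1-\zeta^*\zeta\|_\varphi\le5\eta$.
\item $\|u-\zeta\|_\varphi=\|u^*-\zeta^*\|_\varphi\le15\eta$.
\item $\|u-y\|_\varphi\le18\eta$ and $\|u^*+y\|_\varphi\le18\eta$.
\end{enumerate}
\end{teo}
\begin{proof}
Put $b=y\chi(y^*y)=\chi(yy^*)y$ and $e=(1-2yy^*)_+$, so that $w=be$. Both are contractions, since $t\chi(t)^2\le1$. As $(1-2t)_+\chi(t)=0$, we have $eb=0$, and therefore $w^2=0$. It follows that $\zeta^*\zeta=w^*w+ww^*$ is a sum of two positive contractions with zero product. Hence $\|\zeta\|\le1$.

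For $t\ge0$ one has
$$
t(1-\chi(t))^2\le4(1-t)^2,\quad 0\le1-t\chi(t)^2\le5|1-t|,\quad (1-(1-2t)_+)^2\le2t.
$$
The first two inequalities follow from $1-\chi(t)\le2(1-t)$ when $t\le1$, and from $t\chi(t)^2=1$ when $t\ge1$. By the functional calculus,
$$
\|y-b\|_\varphi\le2\|1-y^*y\|_\varphi,\quad \|1-b^*b\|_\varphi\le5\|1-y^*y\|_\varphi,\quad \|1-e\|_\varphi\le\sqrt2\,\|y^*\|_\varphi.
$$
Also $ww^*\le bb^*\le yy^*$, so that $\|w^*\|_\varphi\le\|y^*\|_\varphi$. The first assertion now follows from the identities
\begin{align*}
y-\zeta&=(y-b)+b(1-e)+w^*,\\
1-\zeta^*\zeta&=(1-e)+e(1-b^*b)+eb^*b(1-e)-ww^*.
\end{align*}

The function $t\mapsto e^{i\pi t/2}-it$ vanishes at $t=\pm1$ and has Lipschitz constant less than $3$. So its modulus is at most $3(1-|t|)\le3(1-t^2)$ on $[-1,1]$. The element $u-\zeta$ is normal, and we obtain $|u-\zeta|^2\le9(1-\zeta^*\zeta)^2$. This proves the second assertion. The third follows from the other two, because $\zeta^*=-\zeta$.
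\end{proof}

\begin{rem}
Suppose that $y^*y\xi=\xi$ and $y^*\xi=0$, so that $y\xi$ is a unit vector orthogonal to $\xi$. The theorem, applied to the vector state of $\xi$, gives $\zeta\xi=y\xi$ and $\zeta^2\xi=-\xi$. Since $\|\zeta\|\le1$, the lifting $\zeta$ is minimal, and
$$
e^{t\zeta}\xi=\cos(t)\,\xi+\sin(t)\,y\xi.
$$
For $t\in[0,\pi/2]$ this is an arc of a great circle, with length $\pi/2$ both in the quotient metric and in the smaller Hilbert metric. It is therefore a minimal curve of $\oo$. The vectors $R(y)\xi$ and $R(y)^*\xi$ are reached by following this geodesic forwards and backwards.
\end{rem}

\section{Almost invariant random isometries}

For a finite family $x=(x_j)$ and a scalar matrix $\sigma$ we write $(\sigma x)_j=\sum_l\sigma_{jl}x_l$. The QTS property enters the construction only through the next result. Note that its estimate holds in norm, and hence for all states at once.

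\begin{prop}\label{columns}
Suppose that $\A$ has the QTS property and satisfies (H). Let $F\subset U(\A)$ be finite and $\varepsilon>0$. Then there are a finite family $x=(x_j)$ in $\A$ and scalar unitary matrices $\sigma_g$, $g\in F$, such that
$$
\sum_jx_j^*x_j=1\quad\hbox{ and }\quad\sum_j|gx_j-(\sigma_gx)_j|^2\le\varepsilon^2\quad\hbox{ for all }g\in F.
$$
\end{prop}
\begin{proof}
Given a finite family $x$ with $\sum x_j^*x_j\le1$ and unitary matrices $\sigma=(\sigma_g)_{g\in F}$ of the corresponding size, consider the positive element
$$
D(x,\sigma)=1-\sum_jx_j^*x_j+\sum_{g\in F}\sum_j|gx_j-(\sigma_gx)_j|^2.
$$
Let ${\cal D}\subset\A$ be the set of all such elements, for families $x$ in $\A$.

We claim that $\inf_{D\in{\cal D}}\tau(D)=0$ for each tracial state $\tau$. Indeed, $\tau$ is a normal trace on $\M$, so $\tau(p_2)=0$. Take $\N_1$ and $g_1$ as in Lemma \ref{finite} for the state $\tau$. Let $x$ be the family of Lemma \ref{matrices} for $\N_1$, and choose $\sigma_g$ with $g_1x_j=(\sigma_gx)_j$. Since $\sum x_j^*x_j=\sum x_jx_j^*=p_1$,
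$$
\tau(D(x,\sigma))=\sum_{g\in F}\sum_j\tau\left(x_j^*|g-g_1|^2x_j\right)=\sum_{g\in F}\|gp_1-g_1\|_\tau^2,
$$
which can be made arbitrarily small. By Kaplansky's theorem in matrices over $\A$, the column $x$ is a strong$^*$ limit of columns of norm at most $1$ with entries in $\A$. The claim follows.

Fix $0<\delta<1$ with $\delta/(1-\delta)\le\varepsilon^2$, and let $f(t)=(\delta-t)_+$. Let $I$ be the closed ideal generated by the elements $f(D)$, $D\in{\cal D}$. If $I$ were proper, some tracial state $\tau$ would vanish on $I$. As $\delta-D\le f(D)$, this would give $\tau(D)\ge\delta$ for all $D\in{\cal D}$, against the claim. So $I=\A$.

The algebraic ideal generated by the elements $f(D)^2$ is then dense, and so it contains $1$. Write $1=\sum a_if(D_i)^2a_i'$, a finite sum. Then
$$
\sum_i\left(a_if(D_i)^2a_i^*+(a_i')^*f(D_i)^2a_i'\right)\ge2.
$$
Multiplying this sum on both sides by its inverse square root and relabelling, we find $c_i\in\A$ and $D_i=D(x^i,\sigma^i)\in{\cal D}$ such that the elements $b_i=f(D_i)c_i$ satisfy $\sum b_i^*b_i=1$.

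Consider the family $x=(x^i_jb_i)_{i,j}$ and the matrices $\sigma_g=\bigoplus_i\sigma_g^i$. Then $a=\sum_{i,j}|x^i_jb_i|^2\le1$, and since $tf(t)^2\le\delta f(t)^2$ for $t\ge 0$,
$$
D(x,\sigma)=\sum_ib_i^*D_ib_i\le\delta\sum_ib_i^*b_i=\delta.
$$
In particular $a\ge1-\delta$. Multiplying each member of $x$ on the right by $a^{-1/2}$, we obtain the required family.
\end{proof}

In $\M_2$ there is enough room to combine such a family into one random element, which is nearly an isometry with small range. From now on $\eta_\varphi$, $\zeta$ and $R$ are computed in the algebra ${\cal B}=\M_2$, whose unit is $p_2$.

\begin{prop}\label{gauss}
Under the hypotheses of Proposition \ref{columns}, there is a constant $\beta$ such that for each $n\ge1$ there is a random element $y$ of $\M_2$ with the following properties.
\begin{enumerate}
\item $\E y^*y=p_2$ and $\E yy^*\le\beta/n$. Moreover $\E\eta_\varphi(y)^2\le4\beta/n$ for every state $\varphi$.
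\item The elements $iy$ and $y$ have the same distribution.
\item For each $g\in F$ there is a random element $y_g$, defined on the same probability space and with the same distribution as $y$, such that $\E|gy-y_g|^2\le\varepsilon^2$.
\end{enumerate}
If a finite dimensional unital $*$-subalgebra $\N_2\subset\M_2$ is given, one can also arrange that $ky^*$ and $y^*$ have the same distribution for all $k\in U(\N_2)$.
\end{prop}
\begin{proof}
Let $x$ and $\sigma_g$ be as in Proposition \ref{columns}, and put $\beta=\|\sum x_jx_j^*\|$. Choose isometries $v_1,\dots,v_n$ of $\M_2$ with orthogonal ranges. For a double index $\mu=(j,l)$ put $a_\mu=n^{-1/2}x_jv_l$. Then
$$
\sum_\mu a_\mu^*a_\mu=p_2,\qquad\sum_\mu a_\mu a_\mu^*=\frac1n\sum_jx_j\Big(\sum_lv_lv_l^*\Big)x_j^*\le\frac\beta n.
$$
Let $\gamma_\mu$ be independent standard complex Gaussian variables, with $\E|\gamma_\mu|^2=1$, and set
$$
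y=\sum_\mu\gamma_\mu a_\mu,\qquad y_g=n^{-1/2}\sum_{j,l}\gamma_{(j,l)}\,(\sigma_gx)_j\,v_l.
$$
The statements on $\E y^*y$ and $\E yy^*$ are immediate. The formula for the fourth moments of the $\gamma_\mu$ gives
$$
\E(y^*y)^2=\Big(\sum_\mu a_\mu^*a_\mu\Big)^2+\sum_\mu a_\mu^*\Big(\sum_\nu a_\nu a_\nu^*\Big)a_\mu\le\Big(1+\frac\beta n\Big)p_2.
$$
Thus $\E(p_2-y^*y)^2\le\beta/n$, and the bound for $\eta_\varphi$ follows.

The distribution of the vector $(\gamma_\mu)$ is invariant under unitary matrices, so $iy$ and $y_g$ are distributed as $y$. Furthermore
$$
\E|gy-y_g|^2=\frac1n\sum_lv_l^*\Big(\sum_j|gx_j-(\sigma_gx)_j|^2\Big)v_l\le\varepsilon^2.
$$
For the last assertion, replace $y$ and $y_g$ by $yh^*$ and $y_gh^*$, where $h$ is Haar distributed in $U(\N_2)$ and independent of the $\gamma_\mu$. This leaves $yy^*$ unchanged, and conjugates $y^*y$ and $|gy-y_g|^2$ by $h$. Hence the three properties are preserved.
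\end{proof}

\section{Strong amenability of $\A$}

We first produce random unitaries of $\M$ which are almost invariant when tested against bilinear forms.

\begin{lem}\label{average}
Suppose that $\A$ is nuclear and has the QTS property. Let $F\subset U(\A)$ be finite, $\varphi$ a state and $\varepsilon>0$. There are a random symmetry $s\in\M_1$ and random elements $y_n\in\M_2$ as in Proposition \ref{gauss}, such that the unitaries
$$
u_n=is+R(y_n)=\exp\left(\tfrac\pi2\left(is+\zeta(y_n)\right)\right)\in U(\M)
$$
have the following property. If $V$ is a bilinear form on $\M\times\M$ which satisfies (\ref{groth}), and $Q(a)=V(a,a^*)$, then
$$
\limsup_{n\to\infty}\left|\E Q(gu_n)-\E Q(u_n)\right|\le7\varepsilon\quad\hbox{ for all }g\in F.
$$
\end{lem}
\begin{proof}
Take $\N_1$ and $g_1$ from Lemma \ref{finite}, and let $s$ and $h$ be the random elements of $\N_1$ in Lemma \ref{matrices}. Since $\M_2$ is injective, there are a finite dimensional unital $*$-subalgebra $\N_2\subset\M_2$ and unitaries $g_2\in\N_2$ with $\|gp_2-g_2\|_\varphi^\sharp<\varepsilon$ for $g\in F$. Let $y=y_n$ be given by Proposition \ref{gauss} for $F$, $\varepsilon$ and $\N_2$, independent of $s$. Below, $o(1)$ refers to $n\to\infty$, with all the other data fixed.

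For a random element $a$, put $\tn{a}=\big(\E(\|a\|_\varphi^\sharp)^2\big)^{1/2}$. By (\ref{groth}) and the Cauchy--Schwarz inequality,
\begin{equation}\label{cs}
|\E Q(a)-\E Q(b)|\le\tn{a-b}\,\big(\tn{a}+\tn{b}\big).
\end{equation}

Let $g\in F\cup\{1\}$. By Proposition \ref{gauss}.1, both $\tn{gy}$ and $\tn{gy^*}$ are at most $1+o(1)$. Theorem \ref{lift}.3 gives
$$
\|g(R(y)-y+y^*)\|_\varphi\le19\,\eta_\varphi(y),\qquad\|(R(y)^*-y^*+y)g^*\|_\varphi\le19\,\eta_{\varphi_g}(y).
$$
Hence $\tn{gR(y)-g(y-y^*)}=o(1)$.

Now expand $Q(gu_n)$. The terms which contain both $s$ and $R(y)$ have mean zero, because $(-s,y)$ is distributed as $(s,y)$. Next, $\E Q(igs)=\E Q(gh)$ by Lemma \ref{matrices}.2. Finally, the mixed terms of $Q(g(y-y^*))$ are $-V(gy,yg^*)$ and $-V(gy^*,y^*g^*)$. They change sign when $y$ is replaced by $iy$, so they also have mean zero. Using (\ref{cs}) we conclude that
\begin{equation}\label{split}
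\E Q(gu_n)=\E Q(gh)+\E Q(gy)+\E Q(gy^*)+o(1).
\end{equation}
For $g\in F$, we compare each of these three terms with its value at $g=1$.

The element $g_1h$ is distributed as $h$, and $\tn{gh-g_1h}\le\varepsilon$. So the first term changes by at most $2\sqrt2\,\varepsilon$.

The element $y_g$ is distributed as $y$, and
$$
\E\|gy-y_g\|_\varphi^2\le\varepsilon^2,\qquad\E\|y^*g^*-y_g^*\|_\varphi^2\le4\beta/n.
$$
So the second term changes by at most $2\varepsilon+o(1)$.

The element $g_2y^*$ is distributed as $y^*$. Since $\E yy^*\le\beta/n$ and $\E y^*y=p_2$,
$$
\E\|(g-g_2)y^*\|_\varphi^2\le4\beta/n,\qquad\E\|y(g-g_2)^*\|_\varphi^2=\|(gp_2-g_2)^*\|_\varphi^2\le\varepsilon^2.
$$
So the third term also changes by at most $2\varepsilon+o(1)$. As $2\sqrt2+4<7$, the lemma follows from (\ref{split}).
\end{proof}

For $r>0$ put
$$
{\cal C}_r={\rm conv}\{e^z\otimes e^{-z}: z\in\A_{ah},\ \|z\|\le r\}\subset\A\hat\otimes\A.
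$$

\begin{teo}\label{main}
For a unital $C^*$-algebra $\A$, these conditions are equivalent:
\begin{enumerate}
\item $\A$ is nuclear and has the QTS property.
\item $\A$ has an approximate diagonal in ${\cal C}_{\pi/2}$.
\item $\A$ is strongly amenable.
\item $\A$ is symmetrically amenable.
\end{enumerate}
\end{teo}
\begin{proof}
Assume 1, and let $F\subset U(\A)$ be finite. We claim that $0$ lies in the norm closure of the convex set
$$
\{(g\cdot\Delta\cdot g^*-\Delta)_{g\in F}:\Delta\in{\cal C}_{\pi/2}\}\subset(\A\hat\otimes\A)^F.
$$
If not, the Hahn--Banach theorem provides bounded bilinear forms $V_g$ and a constant $c>0$ such that the function
\begin{equation}\label{phi}
\Phi(a)=\re\sum_{g\in F}\big(V_g(ga,a^*g^*)-V_g(a,a^*)\big)
\end{equation}
satisfies $\Phi(e^z)\ge c$ for all $z\in\A_{ah}$ with $\|z\|\le\pi/2$. By Remark \ref{known}.3 we may assume that all the $V_g$ are defined on $\M\times\M$ and satisfy (\ref{groth}) for one state $\varphi$. Then $\Phi$ is strong$^*$ continuous. By Remark \ref{known}.4, $\Phi(e^z)\ge c$ for all $z\in\M_{ah}$ with $\|z\|\le\pi/2$.

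The unitaries $u_n$ of Lemma \ref{average} are of this form, because $is$ and $\zeta(y_n)$ are contractions in different summands. Therefore
$$
c\le\limsup_n\E\Phi(u_n)\le7|F|\,\varepsilon,
$$
which is absurd for small $\varepsilon$. This proves the claim. The elements of ${\cal C}_{\pi/2}$ have norm at most $1$ and are mapped to $1$ by multiplication. Moreover $\|g\cdot\Delta-\Delta\cdot g\|=\|g\cdot\Delta\cdot g^*-\Delta\|$, and the unitaries span $\A$. Thus 2 holds.

Clearly 2 implies 3. Assume 3, and for a convex combination $\Delta=\sum t_iu_i\otimes u_i^*$ put
$$
\Delta'=\sum_{i,j}t_it_j\,u_iu_j^*\otimes u_ju_i^*.
$$
This tensor is flip invariant. It is the image of $\Delta$ under the contractive bimodule map $a\otimes b\mapsto\sum_jt_j\,au_j^*\otimes u_jb$. So this operation turns the given approximate diagonal into a symmetric one, and 4 holds. That 4 implies 1 is part of Ozawa's theorem \cite{ozawa1} quoted in the Introduction.
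\end{proof}

\begin{rem}
The tensor $\Delta'$ is again a convex combination of tensors $u\otimes u^*$. So our definition agrees with that of \cite{ast}, where flip invariance is also required. The theorem also gives Johnson's original formulation. Let $d$ be a bounded derivation of $\A$ into the dual of a unital Banach bimodule, and let $f$ be a weak$^*$ cluster point of the averages $\sum t_i\,d(u_i)u_i^*$ along the approximate diagonal. From $d(gu)(gu)^*=d(g)g^*+g\,d(u)u^*g^*$ we get $d(g)=fg-gf$ for all $g\in U(\A)$. Thus $d$ is implemented by an element of the weak$^*$ closed convex hull of $\{d(u)u^*:u\in U(\A)\}$.
\end{rem}

The radius $\pi/2$ arose as the length of the geodesic in Section 3. It cannot be lowered.

\begin{prop}\label{radius}
If $\A$ has an approximate diagonal in ${\cal C}_r$ for some $r<\pi/2$, then $\A$ is finite dimensional.
\end{prop}
\begin{proof}
Let $\rho$ be the direct sum of $k$ pairwise inequivalent irreducible representations, on spaces $\h_1,\dots,\h_k$. Choose unit vectors $\xi_i\in\h_i$, put $\xi=k^{-1/2}(\xi_1,\dots,\xi_k)$, and let $P$ be the projection onto $\mathbb C\xi$. Let $T_\lambda$ be the image of the approximate diagonal under $a\otimes b\mapsto\rho(a)P\rho(b)$, and let $T$ be a weak operator cluster point of this net. Then $T$ commutes with $\rho(\A)$, so it acts as a scalar $t_i\ge0$ on each $\h_i$. The compression of $T_\lambda$ to $\h_i$ is positive with trace $1/k$. Hence $t_i\le1/(k\dim\h_i)$.

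If $u=e^z$ with $\|z\|\le r$, then $\re u\ge\cos r$, and so $|\langle\rho(u)\xi,\xi\rangle|^2\ge\cos^2r$. Averaging and passing to the limit,
$$
0<\cos^2r\le\langle T\xi,\xi\rangle\le\frac1{k^2}\sum_{i=1}^k\frac1{\dim\h_i}.
$$
The case $k=1$ shows that all irreducible representations are finite dimensional. The general case shows that there are at most $\cos^{-2}r$ classes of them. Their direct sum is faithful, so $\dim\A<\infty$.
\end{proof}

As usual, a $C^*$-algebra without unit is called strongly amenable if its unitization is.

\begin{coro}
\begin{enumerate}
\item A simple unital $C^*$-algebra is strongly amenable if and only if it is nuclear and stably finite.
\item A $C^*$-algebra without unit is strongly amenable if and only if it is nuclear and each of its nonzero unital quotients has a tracial state. In particular, stable nuclear algebras and simple nuclear algebras without unit are strongly amenable.
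\item If $\A$ and ${\cal B}$ are unital and nonzero, and $\A\otimes_{\min}{\cal B}$ is strongly amenable, then so is $\A$.
\end{enumerate}
\end{coro}
\begin{proof}
A simple unital nuclear algebra has a tracial state if and only if it is stably finite \cite{bh,haagerup3}. This gives 1.

For 2, let ${\cal B}^+$ be the unitization of ${\cal B}$, and $I$ a proper closed ideal of ${\cal B}^+$. If $I\subset{\cal B}$, then ${\cal B}^+/I$ has a character. Otherwise ${\cal B}^+/I$ is a unital quotient of ${\cal B}$, and all nonzero unital quotients of ${\cal B}$ arise in this way. Stable algebras and simple algebras without unit have no such quotients.

In 3, $\A$ is nuclear because it is the range of a conditional expectation on a nuclear algebra. A nonzero quotient $\A/I$ embeds unitally in $(\A/I)\otimes_{\min}{\cal B}$, which is a quotient of $\A\otimes_{\min}{\cal B}$ and so has a tracial state.
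\end{proof}

\section{Skew-amenability of $U(\A)$}

In this section $U(\A)$ carries the weak topology of the Banach space $\A$. For unitaries one has
$$
|\varphi(u-v)|^2\le\|u-v\|_\varphi^2=2-2\,\re\varphi(v^*u).
$$
So this topology is defined by the left invariant pseudometrics $\|u-v\|_\varphi$, with $\varphi$ a state. Denote by $LUC$ the space of bounded functions on $U(\A)$ which are uniformly continuous for this family of pseudometrics. The group is {\it skew-amenable} if there is a mean on $LUC$ which is invariant under left translations \cite{pestov}.

Here only the vectors $u\xi$ have to be controlled, and not the vectors $u^*\xi$. For this reason the injectivity of $\M_2$ is not needed.

\begin{teo}\label{skew}
The group $U(\A)$ is skew-amenable in the weak topology if and only if $\A$ has the QTS property and $\pi_\tau(\A)''$ is injective for every tracial state $\tau$.
\end{teo}
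\begin{proof}
Both conditions are shown to be necessary in \cite[Section 4.3]{ast}. Assume that they hold, and fix a finite set $F\subset U(\A)$, a state $\varphi$ and $\varepsilon>0$. Take $\N_1$ and $g_1$ from Lemma \ref{finite}, and $y$, $y_g$ from Proposition \ref{gauss}. Let $h$ be Haar distributed in $U(\N_1)$, independent of $y$ and the $y_g$. The random unitaries
$$
u=h+R(y),\qquad u_g=g_1h+R(y_g)
$$
of $\M$ have the same distribution. By Theorem \ref{lift}.3,
$$
\|gu-u_g\|_\varphi\le\|(g-g_1)h\|_\varphi+18\,\eta_\varphi(y)+\|gy-y_g\|_\varphi+18\,\eta_\varphi(y_g).
$$
Hence $\E\|gu-u_g\|_\varphi\le3\varepsilon$ for all $g\in F$, if $n$ is large.

Now let $S$ be a finite set of states. Apply the above with $\varphi$ the average of $S$, and with $\varepsilon/(3|S|)$ in place of $\varepsilon$. For each index $\lambda=(F,S,\varepsilon)$ we obtain equally distributed random unitaries $u^\lambda$, $u_g^\lambda$ such that
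$$
\E\|gu^\lambda-u_g^\lambda\|_\psi\le\varepsilon\quad\hbox{ for all }g\in F,\ \psi\in S.
$$

By Remark \ref{known}.4, each $f\in LUC$ has a unique uniformly continuous extension to $U(\M)$. Thus $m_\lambda(f)=\E f(u^\lambda)$ is a mean on $LUC$. Given $f$ and $\theta>0$, choose a state $\psi$ and $\delta>0$ such that $|f(v)-f(v')|\le\theta$ whenever $\|v-v'\|_\psi<\delta$. If $g\in F$ and $\psi\in S$, Markov's inequality gives
$$
|\E f(gu^\lambda)-\E f(u^\lambda)|\le\E|f(gu^\lambda)-f(u_g^\lambda)|\le\theta+2\|f\|_\infty\,\varepsilon/\delta.
$$
Let $F$ and $S$ increase and $\varepsilon$ decrease to $0$. Any weak$^*$ cluster point of the net $m_\lambda$ is a left invariant mean.
\end{proof}

Paterson \cite{paterson} proved that $\A$ is nuclear if and only if $U(\A)$ is amenable in the weak topology. Together with Theorems \ref{main} and \ref{skew}, this gives the corresponding statement for strong amenability.

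\begin{coro}
A unital $C^*$-algebra is strongly amenable if and only if its unitary group, with the weak topology, is both amenable and skew-amenable.
\end{coro}

\section{Open problem: diagonals made of symmetries}

Up to the factor $i$, the unitaries of Lemma \ref{average} are close to symmetries of $\A^{**}$. This suggests asking which strongly amenable algebras have an approximate diagonal in
$$
{\cal S}={\rm conv}\{s\otimes s: s\in\A\hbox{ a symmetry}\}.
$$
Some supply of projections is needed, since ${\cal S}=\{1\otimes1\}$ when $\A$ has only the trivial ones. We do not know an exact criterion, but there is a simple sufficient condition. Recall that $\A$ has {\it real rank zero} if its invertible hermitian elements are dense among the hermitian elements.

\begin{prop}
If $\A$ is nuclear, has the QTS property and has real rank zero, then it has an approximate diagonal in ${\cal S}$.
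\end{prop}
\begin{proof}
Suppose not. As in Theorem \ref{main}, there are a function $\Phi$ of the form (\ref{phi}), with all the $V_g$ satisfying (\ref{groth}), and $c>0$, such that $\Phi\ge c$ on the symmetries of $\A$. Put $\psi=\varphi+\sum_{g\in F}\varphi_g$. If $a\in\A$ is an invertible hermitian contraction, then ${\rm sgn}(a)$ is a symmetry of $\A$, and $({\rm sgn}(a)-a)^2\le(1-a^2)^2$. By (\ref{groth}) there is a constant $C$, depending only on $|F|$, such that
$$
\Phi(a)\ge c-C\|1-a^2\|_\psi.
$$
This inequality extends to all hermitian contractions of $\A$ by the hypothesis on the real rank, and then to those of $\M$ by Kaplansky's theorem.

With the notation of Lemma \ref{average}, apply it to $a_n=s-i\zeta(y_n)$. We have
$$
1-a_n^2=p_2-\zeta(y_n)^*\zeta(y_n),\qquad u_n-ia_n=R(y_n)-\zeta(y_n).
$$
By Theorem \ref{lift} and Proposition \ref{gauss}.1, $\E\|1-a_n^2\|_\psi\to0$, and $\tn{g(u_n-ia_n)}\to0$ for $g\in F\cup\{1\}$. Since $\Phi(ia_n)=\Phi(a_n)$, it follows from (\ref{cs}) that
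$$
c\le\limsup_n\E\Phi(a_n)=\limsup_n\E\Phi(u_n)\le7|F|\,\varepsilon.
$$
This is a contradiction when $\varepsilon$ is small.
\end{proof}

\end{document}
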